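\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\begin{center}
{\LARGE Traces on FRT-duals\\[2mm] and the Skein Algebra of the Torus}
\end{center}
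\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be a connected complex semi-simple Lie group and suppose that $q$ is
not a root of unity. The integrable modules of the FRT-dual
$\C_q[G]^{\mathrm{op}}\bowtie U_q(\g)$ are the modules of a Hecke algebra.
For simply connected $G$ this algebra is shown to be affine quasi-hereditary.
For every $G$ its cocentre and its Hochschild homology are computed.
The cocentre is the $G$-skein algebra of the torus. It turns out to be a
product, indexed by $\pi_1(G)$, of algebras of reflection group invariants in
quantum tori. This extends the theorem of Frohman and Gelca and the quantum
Harish-Chandra isomorphism from type $A$ to all semi-simple groups.
As an application the dimensions of the skein modules of all lens spaces are
found. They are invariant under Langlands duality.
\end{abstract}

\section{Overview}

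Let $G$ be a connected complex semi-simple Lie group with Lie algebra $\g$, and
suppose that $q\in\C^\times$ is not a root of unity. Confirming a conjecture
from [Ho], Kr\"ahmer [Kr] identified the FRT-dual of $\C_q[G]\bowtie\C_q[G]$ with
$$
 D_G:=\C_q[G]^{\mathrm{op}}\bowtie U_q(\g).
$$
For real $q$ this is the enveloping algebra of the complex quantum group, for
instance of the quantum Lorentz group [PW]. He also showed that it is a proper
subalgebra of $U_q(\g)\otimes U_q(\g)$, in contrast with the classical case.

The representations of the quantum group give $D_G$-modules which are
integrable, that is, whose restriction to $U_q(\g)$ comes from a
$\C_q[G]$-comodule. The integrable modules are the modules of a monoidal
category $\cH_G$, the Hecke algebra of the quantum group regarded as an algebra
with several objects. In this paper we determine a chain of ideals that
describes $\cH_G$, and we use it to find all traces on $\cH_G$.

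Let $\bP$ be the weight lattice, $\omega_i$ the fundamental weights,
$\bL\subset\bP$ the character lattice of $G$ and $W$ the Weyl group. Put
$$
 T:=\Hom(\bP,\C^\times),\qquad \Pi:=\{z\in T\mid z|_\bL=1\}\simeq\pi_1(G).
$$
For $z\in\Pi$ let $\bP_z$ be the lattice spanned by the $\omega_i$ with
$z(\omega_i)=1$. Let $W_z$ be the group of automorphisms of $\bP_z$ induced by
the elements of $W$ that preserve it. For a lattice $\Lambda\subset\bP$, the
quantum torus $\cD_q(\Lambda)$ has the basis $e_{\kappa,\nu}$,
$\kappa,\nu\in\Lambda$, and the product
$$
 e_{\kappa,\nu}\,e_{\kappa',\nu'}
 =q^{(\kappa,\nu')-(\nu,\kappa')}e_{\kappa+\kappa',\nu+\nu'}.
$$
We prove the following.
\begin{enumerate}
\item If $G$ is simply connected, then $\cH_G$ is affine quasi-hereditary. It
has one layer for each dominant weight $\mu$, with coefficient ring
$\C[T]^{W_\mu}$, where $W_\mu$ is the stabilizer of $\mu$
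(Theorem~\ref{chain}).
\item For every $G$ the Hochschild homology of $\cH_G$ is an explicit space of
differential forms (Theorem~\ref{hoch}). In degree zero there is an isomorphism
of algebras (Theorem~\ref{main})
$$
 \HH_0(\cH_G)\simeq\prod_{z\in\Pi}\cD_q(\bL\cap\bP_z)^{W_z}.
$$
\item The left hand side is the skein algebra $\Sk_G(\Sigma)$ of the torus
$\Sigma=S^1\times S^1$. In particular, for simply connected $G$,
$$
 \Sk_G(\Sigma)\simeq\cD_q(\bP)^W ,
$$
and this isomorphism is $SL(2,\Z)$-equivariant (Theorem~\ref{skein}).
\item For every $G$ the skein module of a lens space $L(p,r)$ has dimension
$|(\bL/p\bL)/W|$. This number is the same for the Langlands dual group
(Corollary~\ref{lens}).
\end{enumerate}

The second result can be read in two ways.

In harmonic analysis it is the analogue of the trace Paley-Wiener theorem and
of the density theorem for $p$-adic groups [BDK], [Ka]. The simple modules of
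$\cH_G$ are known for simply connected $G$ from the work of Joseph and Letzter,
see [Jo], [VY]. Their classification does not detect nilpotent elements or
singularities in the layers of $\cH_G$. The point of Theorem~\ref{chain} is
that there are none. Its classical model is Zhelobenko's theory of minimal
types [Zh], and a counterpart for the reduced $C^*$-algebra is used in [MV].
For affine quasi-hereditary algebras see [Kl].

In topology it describes the quantized character variety of the torus, which is
a Hamiltonian reduction of the algebra of quantum differential operators on $G$
[BBJ], [Co], [GJS]. The algebra $\cD_q(\bP)^W$ has long been the expected
answer, compare [Si]. The isomorphism was proved for $SL(2)$ in [FG]. For $SL(n)$
and $GL(n)$ with generic $q$ see [GJV] and [We], and for a stable version see
[MS]. To our knowledge it was open for general $G$. Its classical counterparts
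are the theorem of Levasseur and Stafford on invariant differential operators
[LS] and the theorem of Li, Nadler and Yun on the commuting stack [LNY]. We use
neither of them. The factors with $z\neq1$ quantize the components of the
moduli space of commuting pairs described in [BFM]. For $G=SO(3)$, for example,
there is one such factor, and it is $\C$.

The method of section~3 combines the projective functors of [BG] with
deformation and reduction to codimension one. The chain of ideals is modelled
on the support filtration of Soergel bimodules [So], [Wi]. The assumption on
$q$ is essential for this method, and we prove nothing at roots of unity.

Section~2 defines $\cH_G$, states the results on $U_q(\g)$ that we need and
introduces the Fourier transform. Section~3 constructs the chain of ideals and
section~4 computes the traces. Section~5 contains the applications to skein
modules.

\section{Preliminaries on $D_G$ and $\cH_G$}

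We fix a logarithm of $q$, so that $q^x$ is defined for $x\in\C$. The scalar
product $(\cdot,\cdot)$ is the one given by the symmetrized Cartan matrix, and
$\alpha^\vee=2\alpha/(\alpha,\alpha)$. We write $\bP^+,\bL^+$ for the sets of
dominant weights and $\rho$ for the half sum of the positive roots. Let $U$ be
the quantum enveloping algebra with generators $E_i,F_i$ and $K_\kappa$,
$\kappa\in\bP$. As in [Kr],
$$
 \Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad
 \Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i .
$$
The $E_i$ generate $U^+$ and the $F_i$ generate $U^-$. Let $\cC$ and $\cC_G$ be
the categories of finite-dimensional modules with weights in $\bP$ and in
$\bL$, respectively. The simple module of highest weight $\mu$ is $V_\mu$, and
$V[\nu]$ denotes a weight space.

For $\lambda\in\C\otimes\bP$ define $t_\lambda\in T$ by
$t_\lambda(\kappa)=q^{2(\lambda,\kappa)}$. The map $\lambda\mapsto t_\lambda$ is
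surjective, it is injective on $\bP$, and it maps every translate of $\bP^+$ to
a Zariski dense set. Let $M(\lambda)$ be the Verma module of highest weight
$\lambda-\rho$ and $L(\lambda)$ its simple quotient. The centre $Z$ of $U$ is
identified with $\C[T]^W$ in such a way that $u\in Z$ acts on $M(\lambda)$ by
$u(t_\lambda)$. We write $\C_t$ for the $Z$-module defined by $t\in T$.

We use two standard facts about $T$. The stabilizer $W_t$ of $t\in T$ is
generated by the reflections $s_\alpha$ with $t(\alpha)=1$. If $W_J$ is a
standard parabolic subgroup and $m_i$ is the sum of the $W_J$-orbit of the
function $\omega_i$ on $T$, then
\begin{equation}\label{inv}
 \C[T]^{W_J}=\C[\,m_i\ (i\in J),\ m_i^{\pm1}\ (i\notin J)\,]
\end{equation}
with algebraically independent $m_i$. In particular, this ring is regular.

Let $\cF\subset U$ be the locally finite part for the adjoint action
$\ad(x)u=x_{(1)}uS(x_{(2)})$, let $\tilde G$ be the universal cover of $G$ and
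let $R$ be the universal R-matrix. Products of l-functionals give a bijection
\begin{equation}\label{rosso}
 \C_q[\tilde G]\rightarrow\cF,\qquad c\mapsto(c\otimes\mathrm{id})(R_{21}R),
\end{equation}
which maps the coefficients of $V_\mu$ onto $\ad(U)K_{2\mu}$, see [Jo], [Bau],
[VY]. So $\cF$ lies in the $\ad$-stable subalgebra $U^{\mathrm{ev}}$ generated
by the $F_i$, $E_iK_i^{-1}$ and $K_{2\kappa}$. We let $z\in\Pi$ act on
$U^{\mathrm{ev}}$ by fixing $F_i$ and $E_iK_i^{-1}$ and multiplying
$K_{2\kappa}$ by $z(\kappa)$. This action commutes with $\ad$ and satisfies
$\Delta\circ z=(\mathrm{id}\otimes z)\circ\Delta$. The map (\ref{rosso}) takes
$\C_q[G]$ onto $\cF^\Pi$.

Define a $Z$-linear category $\cH$ with the same objects as $\cC$ by
$$
 \cH(V,V'):=\{f\in\Hom_\C(V,V')\otimes U\mid
 \Delta(x)f=f\Delta(x)\ \ \forall\,x\in U\}.
$$
Contraction with $V'^*\otimes V$ identifies this space with
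$\Hom_U(V'^*\otimes V,\cF)$. An element $f$ is the same as a family of $U$-linear
maps $f_M:V\otimes M\rightarrow V'\otimes M$, natural in the $U$-module $M$.
Composition of the functors $V\otimes-$ makes $\cH$ a monoidal category, and
$\Pi$ acts on it by monoidal automorphisms. Let $\cH_G$ be the subcategory with
the objects of $\cC_G$ and with
$$
 \cH_G(V,V'):=\cH(V,V')^\Pi .
$$
The embedding of [Kr] identifies $D_G$ with
$(\cF^\Pi\otimes1)\Delta(U_q(\g))$, the smash product for the adjoint action
(compare [Ma], [VY]). Thus $\cH_G(V,V')$ is the space of $D_G$-linear maps from
the module induced from $V'^*$ to the module induced from $V^*$. These induced
modules are projective generators of the category of integrable modules. Hence
integrable $D_G$-modules are the same as $\cH_G$-modules, that is, linear functors
from $\cH_G$ to vector spaces.

The first result that we quote is due to Joseph and Letzter.

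\begin{prop}\label{jl}
The $Z$-module $\cH(V,V')$ is free of rank $\sum_\nu\dim V[\nu]\dim V'[\nu]$.
For every $\lambda$ the map
$$
 \cH(V,V')\otimes_Z\C_{t_\lambda}\rightarrow
 \Hom_U(V\otimes M(\lambda),V'\otimes M(\lambda))
$$
is injective.
\end{prop}

These are the separation of variables theorem and the theorem that the
annihilator of a Verma module in $\cF$ is generated by central elements, see
[JL], [Jo], [Bau], [VY]. The latter follows from the formula for the
Parthasarathy-Ranga Rao-Varadarajan determinant, which is nonzero at the highest
weight of a simple Verma module, since every Verma module contains a simple
one. For the separation theorem and the determinant formula at an arbitrary $q$
which is not a root of unity see also [Ar], section~2.3.

Call a root $\alpha$ {\em integral} for $t\in T$ if
$t(\alpha)=q^{n(\alpha,\alpha)}$ for some $n\in\Z$, and write then
$n=n_\alpha(t)$. Note that
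$$
 s_\alpha t=t\,t_{-n\alpha},\qquad
 n_\alpha(t\,t_\nu)=n_\alpha(t)+(\nu,\alpha^\vee)\quad(\nu\in\bP).
$$
We call $t$ {\em generic} if no root is integral, and {\em dominant} if
$n_\alpha(t)\ge0$ for all positive integral roots. Every $W$-orbit contains a
dominant point. Indeed, a reflection with $\alpha>0$ and $n_\alpha(t)<0$
multiplies $t$ by a positive power of $t_\alpha$, and this can be repeated only
finitely often within a finite orbit.

We write $\lambda'\uparrow\lambda$ if $\lambda'$ arises from $\lambda$ by a
nonempty sequence of steps $\lambda\mapsto\lambda-n\alpha$ with $\alpha>0$ and
$n=n_\alpha(t_\lambda)>0$. Extensions are always taken among weight modules.

\begin{prop}\label{link}
The radical of $M(\lambda)$ has finite length, and its composition factors are
of the form $L(\lambda')$ with $\lambda'\uparrow\lambda$. For
$\lambda'\in\lambda+\bP$ the groups $\Ext^1(M(\lambda'),L(\lambda))$ and
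$\Ext^1(M(\lambda'),M(\lambda))$ vanish unless $\lambda'\uparrow\lambda$.
\end{prop}
\begin{proof}
The first statement is the strong linkage principle. It follows from the
Shapovalov determinant [DK] by Jantzen's sum formula, see [Jo], [VY]. Embed
$L(\lambda)$ into the dual Verma module $M(\lambda)^\vee$. Since
$\Ext^1(M(\lambda'),M(\lambda)^\vee)=0$, the first group is a quotient of
$\Hom(M(\lambda'),M(\lambda)^\vee/L(\lambda))$. This proves its vanishing. The
second group is treated by a composition series.
\end{proof}

The module $V\otimes M(\lambda)$ has a Verma flag in which $M(\lambda+\nu)$
occurs $\dim V[\nu]$ times. It is free over $U^-$ on $V\otimes m$, where $m$ is
the highest weight vector. Its space of $U^-$-coinvariants is identified with
$V$ by
\begin{equation}\label{coinv}
 v\otimes ym\mapsto S^{-1}(y)v,\qquad y\in U^- .
\end{equation}
So $f\in\cH(V,V')$ induces linear maps
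$$
 \hat f(t,\nu):V[\nu]\rightarrow V'[\nu],\qquad t=t_\lambda,\ \nu\in\bP .
$$
By (\ref{coinv}) and the triangular decomposition of $U^{\mathrm{ev}}$ they are
regular functions of $t\in T$, and $\widehat{z(f)}(t,\nu)=\hat f(zt,\nu)$. The
$\cH$-modules
$$
 I(t,\nu):\quad V\mapsto V[\nu],\quad f\mapsto\hat f(t,\nu)
$$
form the principal series. An element $u\in Z$ defines two endomorphisms
$1\otimes u$ and $\Delta(u)$ of each object. They act on $I(t,\nu)$ by $u(t)$ and
$u(t\,t_\nu)$. We put
$$
 X:=(T\times\bP)/W=\coprod_{\mu\in\bP^+}X_\mu,\qquad X_\mu:=T/W_\mu,
$$
and denote the class of $(t,\nu)$ by $[t,\nu]$.

\begin{prop}\label{fourier}
\begin{enumerate}
\item For $f\in\cH(V,V)$ the trace of $\hat f(t,\nu)$ depends only on $[t,\nu]$.
\item For generic $t$ the map $f\mapsto\hat f(t,\cdot)$ is a bijection from
$\cH(V,V')\otimes_Z\C_t$ to $\bigoplus_\nu\Hom_\C(V[\nu],V'[\nu])$.
\item The modules $I(t,\nu)$ with generic $t$ are simple. Two of them are
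isomorphic if and only if they define the same point of $X$.
\item For generic $t$ the pullback of $I(t,\nu)$ along the tensor product of
$\cH$ is
\begin{equation}\label{fusion}
 \bigoplus_{\nu_1+\nu_2=\nu}I(t\,t_{\nu_2},\nu_1)\boxtimes I(t,\nu_2).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Let $s$ be a simple reflection. Take $\lambda\in\bP$ such that $\lambda$ and all
$\lambda+\nu$ with $V[\nu]\ne0$ are strictly dominant. Then the $\lambda+\nu$
have distinct central characters. Hence $V\otimes M(\lambda)$ is a direct sum of
modules $M(\lambda+\nu)$, and its submodule $V\otimes M(s\lambda)$ is a direct
sum of modules $M(s\lambda+s\nu)$. The space
$\Hom(M(s\lambda+s\nu),M(\lambda+\nu))$ has dimension one. So the inclusion
induces injective, hence bijective, maps of the multiplicity spaces. By
naturality they conjugate $\hat f(st_\lambda,s\nu)$ into
$\hat f(t_\lambda,\nu)$. Density of these $t_\lambda$ proves 1.

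For generic $t=t_\lambda$, Proposition~\ref{link} shows that
$V\otimes M(\lambda)\simeq\bigoplus_\nu V[\nu]\otimes M(\lambda+\nu)$ with simple,
pairwise non-isomorphic Verma modules. Thus 2 follows from
Proposition~\ref{jl} by counting dimensions, and 4 by applying this
decomposition twice.

By 2 the $I(t,\nu)$ are simple, and they are pairwise non-isomorphic for fixed $t$.
By 1 the simple modules $I(t,\nu)$ and $I(wt,w\nu)$ have the same character, so
they are isomorphic. Finally, the action of $Z$ determines the orbit $Wt$.
\end{proof}

\section{Minimal types}

Enumerate $\bP^+=\{\mu_1,\mu_2,\ldots\}$ so that the lengths $|\mu_k|$ do not
decrease. We say that the weights in $W\mu_k$ have {\em level} $k$. All weights
of $V_{\mu_k}$ have level at most $k$. Define ideals of $\cH$ by
$$
 \cN_k(V,V'):=\{f\in\cH(V,V')\mid\hat f(\cdot,\nu)=0
 \mbox{ for all $\nu$ of level }>k\}.
$$
Their union is $\cH$, and $\cN_0=0$ by Propositions~\ref{jl} and~\ref{fourier}.

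To study their fibres over a point of $T/W$, we represent it by a dominant
$t=t_\lambda$ and abbreviate
$$
 M_\nu:=M(\lambda+\nu),\qquad L_\nu:=L(\lambda+\nu),\qquad P(V):=V\otimes M_0 .
$$
We work with weight modules of finite length whose composition factors are
among the $L_\nu$, $\nu\in\bP$.

\begin{prop}\label{mono}
If $\lambda+\nu'\uparrow\lambda+\nu$, then $\nu'\neq0$, and $|\nu|<|\nu'|$ or
$\nu\in W_t\nu'$. The last alternative always holds if $n_\alpha(t)=0$ for all
integral roots. The modules $P(V)$ are projective.
\end{prop}
\begin{proof}
It suffices to consider one step $\nu'=\nu-n\alpha$. Here
$n=a+(\nu,\alpha^\vee)>0$ with $a=n_\alpha(t)\ge0$. Hence
$$
 (\nu',\alpha^\vee)=-(n+a),\qquad\nu=\nu'+n\alpha,\qquad
 s_\alpha\nu'=\nu'+(n+a)\alpha .
$$
So $\nu'\neq0$. If $a>0$, then $\nu$ is an interior point of the segment from
$\nu'$ to $s_\alpha\nu'$, and it is shorter than $\nu'$. If $a=0$, then
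$\nu=s_\alpha\nu'$ and $s_\alpha\in W_t$. Since $\nu'\ne0$,
Proposition~\ref{link} shows that $M_0$ is projective. So is $P(V)$, because
$V\otimes-$ has an exact right adjoint.
\end{proof}

\begin{prop}\label{flat}
The $Z$-modules $(\cN_k/\cN_{k-1})(V,V')$ are projective of rank
$|W\mu_k|\dim V[\mu_k]\dim V'[\mu_k]$. For dominant $t$ we have
$\dim\Hom_U(P(V),M_\nu)=\dim V[\nu]$, and $P(V')$ has a filtration
$0=N_0\subset N_1\subset\cdots$ with the following properties:
\begin{enumerate}
\item $N_k/N_{k-1}$ has a Verma flag consisting of the $M_\nu$, $\nu\in W\mu_k$,
each taken $\dim V'[\mu_k]$ times.
\item $\cN_k(V,V')\otimes_Z\C_t=\Hom_U(P(V),N_k)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $A$ be the completed local ring of $\C\otimes\bP$ at $\lambda$, which is
also that of $T$ at $t$. It is faithfully flat over the local ring of $Z$ at
$Wt$. Let $M^A_\nu$ be the Verma module over $U\otimes A$ in which $\lambda$ is
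replaced by the tautological point, and put $P^A(V):=V\otimes M_0^A$. Let $N$ be
a deformed weight module with a finite flag by modules $M^A_{\nu'}$, and let
$\bar N$ be its reduction modulo the maximal ideal. We first claim:
\begin{quote}
$(\ast)$ If $\Ext^1(M_\nu,\bar N)=0$, then $\Ext^1(M_\nu^A,N)=0$, and
$\Hom(M_\nu^A,N)$ is free over $A$ and commutes with base change.
\end{quote}
Indeed, the generators and the Serre relations of $U^+$ give the beginning of a
free resolution of its trivial module. So $\Hom$ and $\Ext^1$ are computed, before
and after base change, by a complex $C^0\rightarrow C^1\rightarrow C^2$ of finite
sums of weight spaces of $N$. These are free $A$-modules of finite rank. Such a
complex is the direct sum of a contractible complex and one whose differentials
vanish modulo the maximal ideal. By assumption the middle term of the latter is
zero. This proves $(\ast)$.

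If $\nu'$ has smaller level than $\nu$, then $\Ext^1(M^A_{\nu'},M^A_\nu)=0$ by
Propositions~\ref{link}, \ref{mono} and $(\ast)$. So a Verma flag of $P^A(V')$ can
be rearranged by increasing level. This gives a filtration $N^A_k$, whose
reduction $N_k$ satisfies 1.

By adjunction and $(\ast)$ with $\nu=0$, the functor $\Hom(P^A(V),-)$ is exact on
short exact sequences of modules with Verma flags. Its values are free and
commute with base change. Over the fraction field of $A$ such modules are direct
sums of simple Verma modules. Hence $\Hom(P^A(V),M_\nu^A)$ has rank
$\dim V[\nu]$. The map
$$
 \cH(V,V')\otimes_ZA\rightarrow\Hom(P^A(V),P^A(V'))
$$
is therefore a map between free modules of the same rank. Its reduction is
injective by Proposition~\ref{jl}, so it is bijective.

Let $f\in\cN_k(V,V')$. The induced map $P^A(V)\rightarrow P^A(V')/N_k^A$ vanishes
on coinvariants. So it vanishes over the fraction field, and hence it is zero.
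Thus
$$
 \cN_k(V,V')\otimes_ZA\subset\Hom(P^A(V),N^A_k).
$$
Both sides have torsion-free quotient in $\cH(V,V')\otimes_ZA$. Both have rank
$\sum\dim V[\nu]\dim V'[\nu]$, summed over the $\nu$ of level at most $k$. For
the left hand side this follows from parts 2 and 3 of
Proposition~\ref{fourier}. So the two sides are equal. This proves 2, and it
shows that $(\cN_k/\cN_{k-1})(V,V')\otimes_ZA$ is free of the stated rank. As
the point of $T/W$ was arbitrary, projectivity follows.
\end{proof}

Projectivity allows us to check the remaining statements in codimension one. We
use that the locus where a map between projective $Z$-modules of equal rank
fails to be bijective is locally the zero set of a determinant. So it is empty
if it contains no hypersurface.

\begin{thm}\label{chain}
Let $\mu=\mu_k$, $B_\mu:=\C[X_\mu]=\C[T]^{W_\mu}$ and $\cJ:=\cN_k/\cN_{k-1}$.
\begin{enumerate}
\item The map $f\mapsto\hat f(\cdot,\mu)$ is an isomorphism of algebras
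$\cJ(V_\mu,V_\mu)\simeq B_\mu$.
\item $\cJ(V_\mu,V)$ and $\cJ(V,V_\mu)$ are projective $B_\mu$-modules of rank
$\dim V[\mu]$.
\item Composition gives a bijection
$\cJ(V_\mu,V')\otimes_{B_\mu}\cJ(V,V_\mu)\rightarrow\cJ(V,V')$.
\end{enumerate}
In particular, $\cN_k$ is generated by the identities of
$V_{\mu_1},\ldots,V_{\mu_k}$.
\end{thm}
\begin{proof}
Note that $\cN_k$ contains every morphism from or to $V_\mu$.

1. The spaces $V_\mu[w\mu]$ have dimension one, so
$\hat f(wt,w\mu)=\hat f(t,\mu)$ by Proposition~\ref{fourier}. Hence the map
identifies $\cJ(V_\mu,V_\mu)$ with a $Z$-subalgebra $B\subset B_\mu$. Both
algebras are projective over $Z$ of rank $|W\mu|$. Consider the finite morphism
$\pi:X_\mu\rightarrow\mathrm{Spec}\,B$.

We show that $\pi$ is injective. Let $t$ be dominant. The points of $X_\mu$ over
$Wt$ are the $[t,\nu]$, where $\nu$ runs through $W\mu$ modulo $W_t$. By
Propositions~\ref{link} and~\ref{mono} there are no extensions between $M_\nu$
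and $M_{\nu'}$ if $\nu,\nu'\in W\mu$ lie in different $W_t$-orbits. So
$P(V_\mu)/N_{k-1}$ is a direct sum indexed by these orbits. The projection onto
a summand lifts to an endomorphism of the projective module $P(V_\mu)$. By
Proposition~\ref{flat} it comes from some $f\in\cH(V_\mu,V_\mu)$. Then
$\hat f(t,\nu)$ is $1$ on the chosen orbit and $0$ on the others. Thus $B$
separates the points of $X_\mu$.

Next, $B$ contains the functions $u(t)$ and $u(t\,t_\mu)$, $u\in Z$. They define
two maps $X_\mu\rightarrow T/W$. The first is \'etale at the image of $t$ if
$W_t\subset W_\mu$, the second if $W_{tt_\mu}\subset W_\mu$. So $\pi$ is
unramified there, unless there are roots $\alpha,\beta$ with
$$
 t(\alpha)=1,\qquad t(\beta)q^{2(\mu,\beta)}=1,\qquad
 (\mu,\alpha)\neq0\neq(\mu,\beta).
$$
Since $q$ is not a root of unity, this forces $\beta\neq\pm\alpha$. These points
therefore lie over a closed subset of $T/W$ of codimension at least two. A
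finite, injective and unramified morphism of complex varieties is a closed
immersion. Hence $B=B_\mu$ outside this subset, and therefore everywhere.

2. Both modules are projective over $Z$, so they are maximal Cohen-Macaulay
over the finite $Z$-algebra $B_\mu$. This algebra is regular by (\ref{inv}), so
they are projective over it. Their rank is given by Proposition~\ref{flat}.

3. By 2 both sides are projective over $Z$ of the same rank. Let $t$ be dominant
and let $N$ be the subquotient $N_k/N_{k-1}$ of $P(V')$. The fibre of the right
hand side is $\Hom_U(P(V),N)$. As $P(V)$ is projective, composition is surjective
on this fibre if $N$ is a quotient of a sum of copies of $P(V_\mu)$. As
$P(V_\mu)$ is projective, it suffices for this that
\begin{equation}\label{visible}
 \Hom_U(P(V_\mu),L_\nu)\neq0\quad\mbox{for every simple quotient $L_\nu$ of }N .
\end{equation}
Here $\nu\in W\mu$. We verify (\ref{visible}) in two cases.

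Suppose that $W_t=1$. The other composition factors $L_{\nu'}$ of $M_\nu$ satisfy
$|\nu'|>|\mu|$ by Proposition~\ref{mono}. So $\nu'$ is not a weight of $V_\mu$,
and $L_{\nu'}$ is not a quotient of $P(V_\mu)$. Since
$\Hom_U(P(V_\mu),M_\nu)\neq0$, we get (\ref{visible}).

Suppose that $n_\alpha(t)=0$ for all integral roots. Then $\uparrow$ preserves
the level. This has two consequences. First, $N$ is a direct summand of $P(V')$,
so $\Hom_U(P(V'),L_\nu)\neq0$. Second,
$[L_\nu]=\sum_{\nu'\in W\mu}c_{\nu'}[M_{\nu'}]$ in the Grothendieck group. Hence
$$
 \dim\Hom_U(P(V''),L_\nu)=\dim V''[\mu]\,\sum_{\nu'}c_{\nu'}
$$
for all $V''$. This is nonzero for $V''=V'$, and therefore also for $V''=V_\mu$.

By the first case the map in 3 can fail to be bijective only over the
hypersurfaces $t(\alpha)=1$. Every irreducible component of such a hypersurface
contains a point whose only integral roots are $\pm\alpha$, since only countably
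many proper subvarieties have to be avoided. This point is dominant and falls
under the second case. So the exceptional locus contains no hypersurface, and it
is empty.
\end{proof}

\section{Traces}

By Theorem~\ref{chain} the modules $\cJ(V_\mu,V)$, $\mu\in\bP^+$, form a vector
bundle $\cE(V)$ on $X$, which is functorial in $V\in\cH$. The group $\Pi$
preserves the ideals $\cN_k$. So it acts on $\cE(V)$, covering the action
$[t,\nu]\mapsto[zt,\nu]$ on $X$. We write $X^z$ and $X^z_\mu$ for the fixed loci
of $z$. For $f\in\cH_G(V,V)$ define a regular function on $X^z$ by
$$
 \Theta_z(f)(x):=\tr\bigl(z\circ f\,|\,\cE(V)_x\bigr).
$$
For generic $t$ we have an isomorphism of $\cH$-modules
\begin{equation}\label{fibre}
 \cE_{[t,\nu]}\simeq I(t,\nu).
\end{equation}
To see this we may assume that $\nu=\mu$ is dominant. Let $v_\mu$ be a highest
weight vector of $V_\mu$. Then $f\mapsto\hat f(t,\mu)v_\mu$ maps the fibre onto
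$V[\mu]$ by Proposition~\ref{fourier}, and the dimensions agree. By density
$\Theta_1(f)[t,\nu]=\tr\hat f(t,\nu)$ for all $t$.

\begin{thm}\label{hoch}
For all $n\ge0$ the functor $\cE$ induces an isomorphism
$$
 \HH_n(\cH_G)\simeq\bigoplus_{z\in\Pi}\ \bigoplus_{\mu\in\bL^+}
 \Omega^n(X^z_\mu)^\Pi .
$$
For $n=0$ its components are the maps $\Theta_z$.
\end{thm}
\begin{proof}
Let $\cH'$ be the full subcategory of $\cH$ on the objects of $\cC_G$. In the
idempotent completion of the crossed product $\cH'\rtimes\Pi$, each $V$ splits
into objects $(V,a)$ indexed by the characters $a\in\bP/\bL$ of $\Pi$. The
objects $(V,0)$ form a copy of $\cH_G$. For $\kappa\in\bP^+$ the module $V$ is a
summand of $V\otimes V_\kappa^*\otimes V_\kappa\in\cC_G$. This object has the
automorphism $1\otimes1\otimes R_{21}R$, on which $\Pi$ acts by the class of
$\kappa$, see (\ref{rosso}). So every $(V,a)$ is a summand of an object $(V'',0)$.
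Thus $\cH_G$ and $\cH'\rtimes\Pi$ are Morita equivalent.

We recall a general fact. Let $H$ be an algebra, $e\in H$ an idempotent, $B=eHe$
and $J=HeH$. Suppose that $He$ and $eH$ are finitely generated projective
$B$-modules and that $He\otimes_BeH\simeq J$. Then
$\HH_*(H,J)\simeq\HH_*(B)$. Moreover, $J$ is an idempotent ideal which is projective
on both sides, so $\HH_*(H,H/J)\simeq\HH_*(H/J)$. We get a long exact sequence
$$
 \cdots\rightarrow\HH_n(B)\rightarrow\HH_n(H)\rightarrow\HH_n(H/J)
 \rightarrow\cdots
$$
The functor $N\mapsto Ne$ on finitely generated projective right modules induces
a retraction of the first map. Hence $\HH_n(H)\simeq\HH_n(B)\oplus\HH_n(H/J)$.

Let $V$ be the sum of the $V_{\mu_k}$ with $\mu_k\in\bL^+$ and $k\le l$. By
Theorem~\ref{chain} we can apply this fact successively to the quotients of
$\cH(V,V)\rtimes\Pi$ by the ideals $\cN_{k-1}(V,V)\rtimes\Pi$, with $e$ the
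projection onto $V_{\mu_k}$. The layers with $\mu_k\notin\bL$ are zero. Passing
to the limit over $l$ we find that $\cE$ induces an isomorphism
$$
 \HH_n(\cH_G)\simeq\bigoplus_{\mu\in\bL^+}\HH_n(B_\mu\rtimes\Pi).
$$
Finally, $X_\mu$ is smooth and affine and $\Pi$ is finite abelian. So the
equivariant Hochschild-Kostant-Rosenberg theorem (see [Bar]) gives
$\HH_n(B_\mu\rtimes\Pi)\simeq\bigoplus_z\Omega^n(X^z_\mu)^\Pi$. In degree zero it
takes an endomorphism $f$ of an equivariant vector bundle to the fibrewise traces
of $z\circ f$.
\end{proof}

The tensor product of $\cH_G$ makes the cocentre $\HH_0(\cH_G)$ an algebra. To
identify it we regard an element of $\cD_q(\Lambda)$ as a function
$\varphi(t,\nu)$ on $\Hom(\Lambda,\C^\times)\times\Lambda$. Namely,
$e_{\kappa,\nu}$ has the value $q^{(\kappa,\nu)}t(\kappa)$ at $(t,\nu)$ and
vanishes at $(t,\nu')$ for $\nu'\neq\nu$. The product becomes
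\begin{equation}\label{product}
 (\varphi\varphi')(t,\nu)=\sum_{\nu_1+\nu_2=\nu}
 \varphi(t\,t_{\nu_2},\nu_1)\,\varphi'(t,\nu_2).
\end{equation}
For $z=1$ this is exactly the rule given by (\ref{fusion}). For the other $z$ we
first describe the fixed locus, compare [BFM]. A statement holds at a very
general point if it holds outside countably many nowhere dense subvarieties.

\begin{prop}\label{fixed}
Let $z\in\Pi$, $J:=\{i\mid z(\omega_i)\neq1\}$ and
$Y:=\{t\in T\mid zt\in W_Jt\}$.
\begin{enumerate}
\item Restriction identifies $Y/W_J$ with the torus $\Hom(\bP_z,\C^\times)$.
\item $W_z$ is generated by the reflections in the walls of the dominant cone of
$\bP_z$.
\item Pullback along $Y\times\bP_z\rightarrow X^z$ is a linear bijection
$$
 \bigoplus_{\mu\in\bL^+}\C[X^z_\mu]^\Pi\rightarrow\cD_q(\bL\cap\bP_z)^{W_z}.
$$
\item A very general $t\in Y$ is generic, and then $[t,\nu]\in X^z$ if and only
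if $\nu\in\bP_z$.
\end{enumerate}
\end{prop}
\begin{proof}
The element $z$ multiplies the coordinate $m_i$ in (\ref{inv}) by
$z(\omega_i)$. This proves 1. It also shows for $\mu\in\bP^+$ that $X_\mu^z$ is
empty unless $\mu\in\bP_z$. In that case it is the irreducible variety
$\{m_i=0,\ i\in J\}$, whose dimension is the rank of $\bP_z$.

Let $\nu\in\bP_z$ have stabilizer exactly $W_J$. For $t\in Y$ we have
$[t,\nu]\in X^z$, so the dominant conjugate $w\nu$ lies in $\bP_z$. Hence
$wW_Jw^{-1}$ contains $W_J$. The two groups are then equal, and $w$ preserves
$\bP_z$. The rays through such $\nu$ are dense. So the closed dominant cone of
$\mathbb{R}\otimes\bP_z$ meets every $W_z$-orbit, necessarily in one point. An
element that moves this cone to an adjacent one therefore fixes the common wall.
This proves 2. We also see that $W$-conjugate elements of $\bP_z$ are
$W_z$-conjugate.

Let $\mu\in\bP^+\cap\bP_z$ and let $W_{z,\mu}$ be its stabilizer in $W_z$. The map
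$Y/W_J\rightarrow X_\mu^z$ is finite between irreducible varieties of the same
dimension. So it embeds $\C[X_\mu^z]$ into the $W_{z,\mu}$-invariants of the group
algebra of $\bP_z$. Consider the $W_J$-orbit sum of a weight $\kappa'$. It is an
eigenfunction for translations by the identity component $T'$ of $T^{W_J}$. Hence
its restriction to $Y$ is zero or a multiple of the orthogonal projection of
$\kappa'$ to the span of $\bP_z$. For $\kappa\in\bP_z$, the $W_\mu$-orbit sum of
$\kappa$ thus restricts to the sum over $W_\mu\kappa\cap\bP_z$ plus shorter
weights.

The set $W_\mu\kappa\cap\bP_z$ is one $W_{z,\mu}$-orbit. Indeed, if $\kappa'$
belongs to it, then $n\mu+\kappa$ and $n\mu+\kappa'$ are $W_z$-conjugate for all
$n\in\Z$, and some element of $W_z$ works for two values of $n$. Induction on
$|\kappa|$ now shows that the embedding is surjective. Taking $\Pi$-invariants
and summing over $\mu\in\bL^+$ gives 3.

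Let $zt=wt$ with $w\in W_J$. If $w\nu=\nu$, then $[t,\nu]\in X^z$, so
$\nu\in W\bP_z$. The lattice $\bP^w$ contains $\bP_z$ and is covered by finitely
many conjugates of it. Hence $\bP^w=\bP_z$, and so $\det w=(-1)^{|J|}$. Let
$\alpha$ be a root of $W_J$. A multiple of $\alpha$ lies in $(w^{-1}-1)\bP$, so
$t(\alpha)$ is a root of unity. It is not $1$, for otherwise the same argument
would apply to $ws_\alpha$, which has the opposite determinant. Thus $\alpha$ is
not integral. The components of $Y$ are cosets of $T'$, and all other roots are
nonconstant on them. So a very general $t\in Y$ is generic. Then $W_t=1$, and
$[t,\nu]\in X^z$ means $w\nu=\nu$. This proves 4.
\end{proof}

\begin{thm}\label{main}
There is an isomorphism of algebras
$$
 \HH_0(\cH_G)\simeq\prod_{z\in\Pi}\cD_q(\bL\cap\bP_z)^{W_z}.
$$
Its component for $z=1$ is $\Theta_1:f\mapsto\tr\hat f$.
\end{thm}
\begin{proof}
By Theorem~\ref{hoch} and Proposition~\ref{fixed} the maps $\Theta_z$ give a
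linear bijection. By (\ref{fusion}) and (\ref{product}) the map $\Theta_1$ is
multiplicative. We show that every $\Theta_z$ becomes multiplicative after a
rescaling.

Let $t\in Y$ be very general and $\nu\in\bP_z$. Through (\ref{fibre}), $z$ acts on
$I(t,\nu)$ by an operator $A(t,\nu)$ with $A(t,\nu)f=z(f)A(t,\nu)$ for all
morphisms $f$ of $\cH$. The summands in (\ref{fusion}) are simple and pairwise
non-isomorphic, so $A(t,\nu)$ permutes them. It preserves a summand if and only if
both factors belong to points of $X^z$. By Proposition~\ref{fixed} this means
$\nu_1,\nu_2\in\bP_z$. By Schur's lemma it acts on such a summand as
$$
 c(\nu_1,\nu_2)\,A(t\,t_{\nu_2},\nu_1)\otimes A(t,\nu_2)
$$
with a scalar $c(\nu_1,\nu_2)$. Taking traces we get
\begin{equation}\label{twisted}
 \Theta_z(f\otimes f')(t,\nu)=\sum_{\nu_1+\nu_2=\nu}c(\nu_1,\nu_2)\,
 \Theta_z(f)(t\,t_{\nu_2},\nu_1)\,\Theta_z(f')(t,\nu_2),
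\end{equation}
where $\nu_1,\nu_2\in\bP_z$.

All operators $A$ satisfy $A^{|\Pi|}=1$, hence so does $c(\nu_1,\nu_2)$. The
isomorphisms (\ref{fusion}) and (\ref{fibre}) are obtained by solving linear
equations with coefficients algebraic in $t$. So $c(\nu_1,\nu_2)$ takes a single
value at the very general points of each component of $Y$. It depends only on the
three points $[t,\nu]$, $[t\,t_{\nu_2},\nu_1]$ and $[t,\nu_2]$ of $X$. Since
$Y/W_J$ is irreducible, $c$ is therefore independent of $t$, and it is
$W_z$-invariant. Decomposing a triple tensor product in two ways shows that $c$ is
a 2-cocycle on $\bP_z$.

If $\nu$ is dominant, then $A(t,\nu)$ is the identity on $V_\nu[\nu]$, because $z$
fixes the identity of $V_\nu$. Moreover, $A(t,\nu)$ commutes with the morphisms of
$\cC$. Applying this to $V_{\nu_1+\nu_2}\subset V_{\nu_1}\otimes V_{\nu_2}$ gives
$c(\nu_1,\nu_2)=1$ for dominant $\nu_1,\nu_2$. These generate $\bP_z$, so the
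bicharacter $c(\nu_1,\nu_2)/c(\nu_2,\nu_1)$ is trivial. Hence
$$
 c(\nu_1,\nu_2)=\phi(\nu_1)\phi(\nu_2)/\phi(\nu_1+\nu_2)
$$
for some $\phi:\bP_z\rightarrow\C^\times$.

We can choose $\phi$ to be $W_z$-invariant. Indeed, for each simple reflection $s$
of $W_z$ the function $\chi_s(\nu):=\phi(s\nu)/\phi(\nu)$ is a character of
$\bP_z$ which is trivial on the kernel of $s-1$. The rank one lattices
$(s-1)\bP_z$ are linearly independent, and $\C^\times$ is divisible. So there is a
character $\chi$ of $\bP_z$ with $\chi(s\nu-\nu)=\chi_s(\nu)$ for all $s$ and
$\nu$. We replace $\phi$ by $\phi/\chi$.

Now multiplication by $\phi(\nu)$ is a linear automorphism of
$\cD_q(\bL\cap\bP_z)^{W_z}$. By (\ref{twisted}) and (\ref{product}) it turns
$\Theta_z$ into a homomorphism of algebras.
\end{proof}

\begin{cor}\label{density}
The functions $\tr\hat f$, $f\in\cH_G(V,V)$, are exactly the $W$-invariant regular
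functions on $(T/\Pi)\times\bL$ which vanish on all but finitely many components.
The characters of the principal series separate the cocentre of $\cH_G$ if and only
if $G$ is simply connected.
\end{cor}

\section{Application to skein modules}

Give $\cC_G$ the ribbon structure defined by $R$ in which the twist acts on $V_\mu$
by $q^{(\mu,\mu+2\rho)}$. The skein module $\Sk_G(M)$ of an oriented 3-manifold $M$
is spanned by the isotopy classes of closed $\cC_G$-coloured ribbon graphs in $M$,
modulo the relations that hold in $\cC_G$ inside embedded balls. For the torus
$\Sigma$ we write $\Sk_G(\Sigma):=\Sk_G(\Sigma\times[0,1])$. It is an algebra under
stacking.

We use two standard cutting formulas, see [Co], [GJS]. First, the skein module of
the product of a surface with $S^1$ is the cocentre of the skein category of the
surface. Second, the skein category of the annulus is equivalent to the category
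with the objects of $\cC_G$ and the morphism spaces
$$
 \bigoplus_{\mu\in\bL^+}\Hom_U(V,V'\otimes V_\mu^*\otimes V_\mu),
$$
where a strand coloured by $V_\mu$ runs around the hole. Thread a strand coloured by
a module $N$ through the hole. Then such a morphism gives a natural map
$V\otimes N\rightarrow V'\otimes N$, in which the strand around the hole acts on
$N$ by (\ref{rosso}). So this category is $\cH_G$, and nesting of annuli is its
tensor product. Therefore
$$
 \Sk_G(\Sigma)\simeq\HH_0(\cH_G)
$$
as algebras. Let $a\in H_1(\Sigma,\Z)$ be the core of the annulus and $b$ the class
of the factor $S^1$. Filling the hole gives a solid torus with meridian $a$ and
longitude $b$. We orient $a$ so that it links the core of the solid torus
positively. We identify $(\kappa,\nu)$ with
$\kappa a+\nu b\in\bP\otimes H_1(\Sigma,\Z)$. Then $SL(2,\Z)$ acts on $\cD_q(\bL)$
by permuting the basis.

\begin{thm}\label{skein}
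There is an isomorphism of algebras
$$
 \Sk_G(\Sigma)\simeq\prod_{z\in\Pi}\cD_q(\bL\cap\bP_z)^{W_z}.
$$
The projection $\Theta_1$ onto $\cD_q(\bL)^W$ is $SL(2,\Z)$-equivariant. It maps
the simple closed curve of class $ma+nb\neq0$, coloured by $V$, to
$$
 \sum_\nu\dim V[\nu]\;e_{m\nu,n\nu}.
$$
Its kernel is the annihilator of the skein module of the solid torus. This kernel
is zero if and only if $G$ is simply connected.
\end{thm}
\begin{proof}
The first and the last statement are contained in Theorem~\ref{main}. Let $N$ be
the vector space with basis $v_\lambda$, $\lambda\in\rho+\bL$. The group $W$
permutes this basis, and $\cD_q(\bL)$ acts by
$$
 e_{\kappa,\nu}v_\lambda=q^{(\kappa,2\lambda+\nu)}v_{\lambda+\nu},
 \qquad\mbox{that is,}\qquad
 \varphi\,v_\lambda=\sum_\nu\varphi(t_\lambda,\nu)v_{\lambda+\nu}.
$$
The skein module of the solid torus is $\HH_0(\cC_G)$. We identify it with the space
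$N^{\mathrm{sgn}}$ of anti-invariants, by sending the core coloured by
$V_{\lambda-\rho}$ to $\sum_w\det(w)v_{w\lambda}$.

The class of $f\in\cH_G(V,V)$ maps the core coloured by $V'$ to the class of
$f_{V'}$. The latter is determined by the traces of $f_{V'}$ on the weight spaces
of $V\otimes V'$. These traces are also defined for highest weight modules in
place of $V'$, and they are additive in exact sequences. For $M(\lambda)$ their
generating function is $\sum_\nu\tr\hat f(t_\lambda,\nu)\ch M(\lambda+\nu)$, since
$V\otimes M(\lambda)$ is free over $U^-$. By the Weyl character formula, $f$
therefore acts on $N^{\mathrm{sgn}}$ as $\Theta_1(f)$. The action of $\cD_q(\bL)^W$
on $N^{\mathrm{sgn}}$ is faithful, as one sees by taking $\lambda$ far from the
walls. This proves the statement on the annihilator.

The Dehn twist $b\mapsto a+b$ extends to the solid torus. It acts there by the
twist of $\cC_G$, so it multiplies $v_\lambda$ by
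$q^{(\lambda,\lambda)-(\rho,\rho)}$. Conjugation by this operator maps
$e_{\kappa,\nu}$ to $e_{\kappa+\nu,\nu}$. Hence $\Theta_1$ is equivariant for this
Dehn twist.

The diffeomorphism of $\Sigma\times[0,1]$ which exchanges $a$ and $b$ and reverses
the interval induces an anti-automorphism $\sigma$ of $\Sk_G(\Sigma)$. Gluing two
solid tori to $S^3$ shows that $\sigma(f)$ is the adjoint of $f$ for the pairing on
$N^{\mathrm{sgn}}$ given by the coloured Hopf link. Up to a nonzero constant this is
the restriction of the pairing
$\langle v_\lambda,v_{\lambda'}\rangle=q^{2(\lambda,\lambda')}$. The latter is
$W$-invariant, and it is nondegenerate by linear independence of characters. The
adjoint of $e_{\kappa,\nu}$ is $e_{\nu,\kappa}$. So $\Theta_1$ is compatible with
$\sigma$ as well. The Dehn twist and its conjugate by $\sigma$ generate $SL(2,\Z)$,
which proves equivariance.

Finally, the curve $b$ coloured by $V$ is the class of the identity of $V$. It is
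mapped to $\sum_\nu\dim V[\nu]e_{0,\nu}$. The formula for the other curves follows
by equivariance.
\end{proof}

Ben-Zvi, Gunningham, Jordan and Safronov conjectured that for generic $q$ the skein
modules of a closed 3-manifold for $G$ and for its Langlands dual $G^\vee$ have the
same dimension, see [Jd]. We confirm this for lens spaces and all $G$. For $SL(2)$
the dimension formula is due to Hoste and Przytycki [HP].

\begin{cor}\label{lens}
For $p\ge1$ and $r$ prime to $p$ we have
$$
 \dim\Sk_G(L(p,r))=|(\bL/p\bL)/W|=\dim\Sk_{G^\vee}(L(p,r)).
$$
This is the number of conjugacy classes of elements $g\in G$ with $g^p=1$.
\end{cor}
\begin{proof}
The lens space is the union of two solid tori with meridians $a$ and $a'=ra+pb$. In
general position a ribbon graph avoids both cores, and an isotopy crosses them one
at a time. So the skein module is the tensor product of the skein modules of the two
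solid tori over $\Sk_G(\Sigma)$, compare [GJS].

Choose a longitude $b'=r'a+sb$ of the second solid torus with $s$ odd. This is
possible, since $s$ is prime to $p$ and may be changed by $p$. Write
$\cD:=\cD_q(\bL)$. Let $N'$ be the space $N$ with the right $\cD$-action in which the
basis element indexed by $\kappa a'+\nu b'$ acts as $e_{\kappa,\nu}$. By
Theorem~\ref{skein} and its proof,
$$
 \Sk_G(L(p,r))\simeq N'^{\,\mathrm{sgn}}\otimes_{\cD^W}N^{\mathrm{sgn}}.
$$
The quantum torus $\cD$ is simple. Its units are multiples of basis elements, so $W$
acts by outer automorphisms. Hence $\cD\rtimes W$ is simple, and the antisymmetrizer
defines a Morita equivalence with $\cD^W$. The tensor product is therefore the space
of $W$-coinvariants of $N'\otimes_\cD N$.

Give $v_{\lambda'}\otimes v_\lambda$ the degree $s\lambda'+\lambda$ modulo $p\bL$. It
lies in $\bL/p\bL$, since $(s+1)\rho\in\bL$. The relations of the tensor product are
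homogeneous. The module $N'$ is induced from a character of the subalgebra with basis
indexed by $\bL a'$. The corresponding basis elements permute the lines $\C v_\lambda$
of $N$ freely, by the translations in $p\bL$. So each homogeneous component of
$N'\otimes_\cD N$ has dimension one. The vectors $v_{\lambda'}\otimes v_\lambda$ of a
given degree are nonzero and differ by rational powers of $q$.

The group $W$ permutes these vectors. The stabilizer of a degree thus acts on its
component by rational powers of $q$ which have finite order, that is, trivially. This
proves the first equality.

The group dual to $\bL/p\bL$ is $\bL^\vee/p\bL^\vee$, where $\bL^\vee=\Hom(\bL,\Z)$ is
the character lattice of $G^\vee$. Each $w\in W$ has equally many fixed points on a
finite abelian group and on its dual, so the numbers of orbits agree. Finally,
$\bL^\vee/p\bL^\vee$ is the $p$-torsion subgroup of a maximal torus of $G$, and two
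elements of this torus are conjugate in $G$ if and only if they are conjugate under
$W$.
\end{proof}

\end{document}
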